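\documentclass[12pt, letterpaper]{article}
\usepackage{amssymb, amsmath}
\usepackage{amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\oX}{\overline{X}}
\newcommand{\oK}{\overline{K}}
\newcommand{\eps}{\varepsilon}

\title{Tate's bound for genus change in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A regular variety $X$ over an imperfect field of characteristic $p$ may become singular over the algebraic closure. If $X$ is a curve, a theorem of Tate says that the genus then drops by at least $(p-1)/2$. In this article, we extend this bound to all dimensions. For $p$ large in terms of $n$ only, every non-canonical point of codimension $n$ of the geometric fibre has local genus at least $\lfloor \eps_n p\rfloor$, where $1-\eps_n$ is the largest log canonical threshold below $1$ on $\mathbb{C}^n$. The bound is sharp for $n\le 3$. In the same range, a log canonical geometric fibre is canonical. We also prove a global bound: a canonically polarized regular variety with finitely many non-smooth points is geometrically canonical once $p$ exceeds a constant multiple of its volume, where the constant depends only on the dimension. The linear order of this bound is optimal.
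\end{abstract}

\tableofcontents

\section{Introduction}
We study the singularities that a regular scheme $X$ of finite type over a field $K$ of characteristic $p>0$ acquires over the algebraic closure $\oK$. The main example of such an $X$ is the generic fibre of a morphism between smooth varieties. Then $\oX=X\otimes_K\oK$ is the geometric generic fibre, and its singularities measure the failure of generic smoothness.

These singularities also cause pathologies in deformation theory. Miyamoto \cite{Miy} showed that locally trivial deformation functors can violate Schlessinger's condition $(H_1)$. His two singularities are $s^p=x^{p+1}$ and $s^p=xz$, and in both cases the cause is the infinitesimal translation in $s$. Twisting a singularity $s^p=f(x)$ by this translation gives the regular scheme $s^p=f(x)+u$, where $u$ is transcendental. Thus both of his singularities occur on some $\oX$. The first has $\delta$-invariant growing with $p$, while the second is canonical for every $p$.

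For curves, this growth is a general fact. Tate \cite{Tat} proved that the drop of the genus is divisible by $(p-1)/2$. In particular, a geometrically integral regular projective curve of arithmetic genus $g$ is smooth if $p>2g+1$. Schr\"oer \cite{Sch2} gave another proof and expected results in higher dimensions. Tanaka \cite{Tan} and Patakfalvi--Waldron \cite{PW} extended the theory to the conductor of the normalization, which sees the singularities of $\oX$ in codimension one. In higher codimension, Hirokado \cite{Hir} and Schr\"oer \cite{Sch1} determined the rational double points that occur, Schr\"oer \cite{Sch1} found several necessary conditions, and Maddock \cite{Mad} bounded the embedding dimension. One is led to ask whether the genus of a singularity of $\oX$ bounds the characteristic in every dimension.

We show that it does, with the best possible constant for $n\le3$. Let $g(\oX,Q)$ denote the local genus at a point $Q$ (Definition \ref{def:genus}). It is the $\delta$-invariant for curves and the geometric genus $p_g$ for normal surface singularities, and it vanishes exactly at canonical points. Put
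$$\eps_n=1-\max\{\lct_0(f)\mid f\in\mathbb{C}[x_1,\dots,x_n],\ \lct_0(f)<1\}.$$
The maximum exists by \cite[Theorem 1.1]{dFEM}, and $\eps_1=1/2$, $\eps_2=1/6$, $\eps_3=1/42$ \cite[Section 8]{Kol1}.

\begin{theorem}\label{thm:A}
For every $n\ge1$ there exists $p_n$ with the following property. Let $X$ be a regular scheme of finite type over a field of characteristic $p\ge p_n$, and let $Q\in\oX$ be a point of codimension $n$ at which $\oX$ is not canonical. Then
$$g(\oX,Q)\ge\lfloor\eps_np\rfloor,$$
and $\oX$ is not log canonical at $Q$.
\end{theorem}

\begin{theorem}\label{thm:B}
Let $X$ be a regular projective scheme of pure dimension $n$ over a field $K$ of characteristic $p\ge p_n$, smooth outside finitely many points. Let $S\subset X$ be the set of points over which $\oX$ is not canonical. For every ample Cartier divisor $H$ we have
$$\Bigl(\eps_n-\frac1p\Bigr)^n\sum_{P\in S}[\kappa(P):K]\le (K_X+2nH)^n .$$
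In particular, if $K_X$ is ample and $p>\bigl((4n+2)/\eps_n\bigr)^nK_X^n$, then $\oX$ is canonical.
\end{theorem}

The number $p_n$ does not depend on the multiplicity, the embedding dimension or the degree of imperfection of the ground field. Our proof does not make it effective. For surfaces, however, no restriction on $p$ is needed: an isolated singularity of $\oX$ is of type $A_{p^e-1}$ or satisfies $p\le 6p_g+5$ (Theorem \ref{thm:surface}). Canonical singularities cannot be excluded in Theorem \ref{thm:A}, as $s^p=xz$ shows. Sharpness is discussed in Remarks \ref{rem:local} and \ref{rem:global}.

Both proofs start from a point $P\in X$ with inseparable residue field. We map $X$ to an affine space $\bA^r$ without changing that residue field, and consider the fibre through $P$. In Section 3 we show that, for large $p$, the ideal of this fibre has log canonical threshold either at least $r$ or at most $(1-\eps_n)r$. The limit argument used there comes from de Fernex--Musta\c{t}\u{a} \cite{dFM} and Koll\'ar \cite{Kol2}. In characteristic $0$ it is completed by the connectedness theorem \cite[Theorem 1.4]{dFEM}. We use instead a subadditivity property of contact loci, an arc-space analogue of the convexity of log canonical thresholds in Xu--Zhuang \cite{XZ}. Theorem \ref{thm:A} is proved in Section 4 by duality, and Theorem \ref{thm:B} in Section 5 by bend and break. These two sections can be read in either order.

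\section{Preliminaries}
A regular scheme of finite type over a field is a local complete intersection. Hence so are all of its base changes, and in particular they are Gorenstein.

\begin{definition}\label{def:genus}
Let $R$ be a Gorenstein local ring essentially of finite type over a field, and let $\theta$ be a generator of $\omega_R$. A \emph{model} of $R$ is a proper birational morphism $Y\to\Spec R_{\mathrm{red}}$ with $Y$ normal. The trace map identifies $H^0(Y,\omega_Y)$ with a submodule of $\omega_R$. The \emph{local genus} of $R$ is
$$g(R)=\sup_Y\ \operatorname{length}_R\ \omega_R/H^0(Y,\omega_Y)\in\mathbb{N}\cup\{\infty\}.$$
We call $R$ \emph{canonical} [resp.\ \emph{log canonical}] if it is reduced and $\theta$ has no poles [resp.\ at most simple poles] on every model. We write $g(\oX,Q)=g(\cO_{\oX,Q})$.
\end{definition}

Thus $R$ is canonical if and only if $g(R)=0$, and in this case it is normal. We do not require log canonical rings to be normal. If a resolution of singularities exists, it attains the supremum, but we never assume that one exists.

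\begin{lemma}\label{lem:bc}
Let $R$ be as above, over a field $F$. Let $F'/F$ be algebraic and let $R'$ be a localization of $R\otimes_FF'$ at a maximal ideal. For a model $Y$ of $R$, let $Y'$ be the normalization of $(Y\otimes_RR')_{\mathrm{red}}$.
\begin{enumerate}
\item[(1)] We have $H^0(Y',\omega_{Y'})\subset H^0(Y,\omega_Y)\otimes_RR'$. If $R'$ is reduced and $\theta$ has a pole along a prime divisor $E\subset Y$, then it has a pole along a divisor of $Y'$ above $E$.
\item[(2)] If $F'$ is the separable closure of $F$, then $g(R')=g(R)$, and $R'$ is log canonical if and only if $R$ is.
\end{enumerate}
\end{lemma}

\begin{proof}
Dualizing sheaves commute with extension of the ground field. So (1) follows from the trace map of the finite morphism $Y'\to Y\otimes_RR'$ and faithful flatness.

In (2), $R'$ is ind-\'etale over $R$. Hence $Y'=Y\otimes_RR'$, and lengths and pole orders are preserved. Every model of $R'$ is dominated by the normalized blow-up of an ideal defined over a finite Galois extension of $F$. Taking the product of the conjugates of this ideal, we see that it is dominated by some $Y'$.
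\end{proof}

We use the following normal form for field extensions, which goes back to Pickert and Kraft \cite{Pic,Kra}. All composita are taken in a fixed algebraic closure of $L$.

\begin{lemma}\label{lem:field}
Let $L/K$ be a finitely generated field extension in characteristic $p$. There is a transcendence basis $t$ such that, with $K'=K(t)^{\mathrm{sep}}$ and $F=\oK(t)^{\mathrm{sep}}$,
$$LK'\simeq K'[T_1,\dots,T_r]/(s_1^{q_1},\dots,s_r^{q_r}).$$
Here $r\ge0$, each $q_j\ge p$ is a power of $p$, $s_j\in T_j+F[T_1,\dots,T_{j-1}]$, and $s_j^{q_j}\in K'[T]$.
\end{lemma}

\begin{proof}
Put $L_i=KL^{p^i}$. Choose inductively finite sets $L\supset B_0\supset B_1\supset\cdots$ such that $B_i^{p^i}$ is a $p$-basis of $L_i/L_{i+1}$. Then $L_i$ is separable algebraic over $K(B_i^{p^i})$. For $N\gg0$ the extension $L_N/K$ is separable. So $t=B_N$ is independent of such $N$ and is a transcendence basis, say with $d$ elements.

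Write $B_0\setminus t=\{\alpha_1,\dots,\alpha_r\}$, put $q_j=p^i$ if $\alpha_j\in B_{i-1}\setminus B_i$, and number the elements so that $q_1\ge\dots\ge q_r$. For $q=q_j$, the element $\alpha_j^q$ is separable over $K(t^q,\alpha_1^q,\dots,\alpha_{j-1}^q)$. Hence it lies in the separably closed field $K(t^q)^{\mathrm{sep}}[\alpha_1^q,\dots,\alpha_{j-1}^q]$. Elements of $K(t^q)^{\mathrm{sep}}$ have $q$-th roots in $F$, so this relation has the form $s_j^{q_j}(\alpha)=0$.

Since $L$ is separable over $K(t,\alpha)$, we have $LK'=K'[\alpha]$. It remains to see that $[LK':K']\ge\prod q_j$. We have $[L:L_N]=p^{Nd}\prod q_j$ and $[L_N(t):L_N]\le p^{Nd}$. Moreover $L_N(t)/K(t)$ is separable and $L/L_N(t)$ is purely inseparable. Thus $[LK':K']=[L:L_N(t)]\ge\prod q_j$.
\end{proof}

Next, we recall two facts on jets. Let $k$ be an algebraically closed field. For a $k$-scheme $V$ of finite type we put
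$$J_m(V)=\Hom(\Spec k[\tau]/(\tau^m),V),$$
and we denote by $J_m(V)_Q$ the jets centred at a closed point $Q$. Note that $\dim J_m(\bA^n)=nm$ with this indexing. Every irreducible component of $J_m(V)_Q$ is stable under rescaling $\tau$, so it contains the constant jet. The log discrepancy of a prime divisor $E$ over a smooth variety is denoted by $A(E)$.

\begin{lemma}\label{lem:zhu}\emph{(\cite[Theorem A]{Zhu})}
Let $M$ be a smooth $k$-variety. An irreducible closed cylinder $C$ in the arc space of $M$ that does not dominate $M$ satisfies $\ord_C=q\ord_E$ and $\operatorname{codim}C\ge qA(E)$ for some divisor $E$ over $M$ and some integer $q\ge1$. Conversely, for every $E$ there is such a cylinder with $\ord_C=\ord_E$ and $\operatorname{codim}C=A(E)$.
\end{lemma}

\begin{lemma}\label{lem:ir}
Let $V$ be a reduced local complete intersection of pure dimension $n\ge1$ over $k$, and let $Q$ be a closed point. If a local generator $\theta$ of $\omega_V$ has a pole along a divisor $E$ with centre $Q$, then $\dim J_m(V)_Q\ge nm$ for some $m\ge1$.
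\end{lemma}

\begin{proof}
The image of $\Omega^n_V\to\omega_V$ is $\operatorname{Jac}_V\cdot\,\omega_V$. So the Mather--Jacobian log discrepancy of $E$ is $1+\ord_E\theta\le0$. Embed $V$ locally in a smooth variety $M$ with codimension $c$. Inversion of adjunction, proved in arbitrary characteristic in \cite[Section 3]{IR}, states that $\operatorname{mld}_{\mathrm{MJ}}(Q;V)=\operatorname{mld}(Q;M,I_V^c)$. Hence some divisor $E'$ over $M$ with centre $Q$ has $A(E')\le c\ord_{E'}I_V$. Apply Lemma \ref{lem:zhu} to $E'$ and take $m=\ord_{E'}I_V$.
\end{proof}

\section{The fibre through an inseparable point}
The goal of this section is to divide the closed points of a regular scheme into two types. We begin with ideals of power series.

Let $L$ be a field with algebraic closure $k$, and let $\fb\subset\fm=(x_1,\dots,x_n)$ be an ideal of $L[[x_1,\dots,x_n]]$. For integers $a,b\ge1$, let $c_\fb(a,b)$ be the codimension of the contact locus
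$$C_\fb(a,b)=\{\gamma\in k[[\tau]]^n\mid \ord_\gamma\fm\ge b,\ \ord_\gamma\fb\ge a\}.$$
This locus is defined modulo $\tau^{\max(a,b)}$. Clearly
\begin{equation}\label{eq:trunc}
C_\fb(a,b)=C_{\fb+\fm^d}(a,b)\quad\text{if } db\ge a.
\end{equation}

\begin{lemma}\label{lem:subadd}
We have $c_\fb(a+a',b+b')\le c_\fb(a,b)+c_\fb(a',b')$.
\end{lemma}

\begin{proof}
We impose the two contact conditions at two different points of a line, and let the points collide. By \eqref{eq:trunc} we may assume that $\fb$ is generated by polynomials $f_j$. Take $N\ge\max(a+a',b+b')$, and let $\mathcal{P}\simeq\bA^{2nN}_k$ be the space of $n$-tuples $\gamma$ of polynomials in $\tau$ of degree less than $2N$. Let $\mathcal{W}\subset\mathcal{P}\times\bA^1$ be the closed set of pairs $(\gamma,z)$ such that
$$\tau^b(\tau-z)^{b'}\mid\gamma_i\quad\text{and}\quad\tau^a(\tau-z)^{a'}\mid f_j(\gamma)\qquad\text{for all }i,j.$$
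By the Chinese remainder theorem, the part of $\mathcal{W}$ over $z\neq0$ is isomorphic to $C\times C'\times\mathbb{G}_m$, where $C$ and $C'$ are the loci $C_\fb(a,b)$ and $C_\fb(a',b')$ modulo $\tau^N$.

Choose components $C_0\subset C$ and $C_0'\subset C'$ of maximal dimension. Both contain the zero jet. Hence the closure of $C_0\times C_0'\times\mathbb{G}_m$ in $\mathcal{W}$ contains the point $(0,0)$. It therefore meets $z=0$ in a set of dimension at least $2nN-c_\fb(a,b)-c_\fb(a',b')$. The fibre of $\mathcal{W}$ over $z=0$ is $C_\fb(a+a',b+b')$ modulo $\tau^{2N}$, and the lemma follows.
\end{proof}

\begin{definition}
Let $\fb$ be generated by $r\ge1$ elements. We say that $(\fb,r)$ is of \emph{type I} if $c_\fb(m,1)\ge rm$ for all $m\ge1$. We say that it is of \emph{type II} if there are a composition $W\to\bA^n_L$ of blow-ups with $L$-smooth centres over the origin, and an $L$-smooth prime divisor $E\subset W$ over the origin, such that
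$$A(E)\le(1-\eps_n)\,r\ord_E\fb.$$
\end{definition}

The following is the key result of this section.

\begin{theorem}\label{thm:gap}
There exists $p_n$ such that, for every field $L$ of characteristic $p\ge p_n$, every pair $(\fb,r)$ is of type I or of type II.
\end{theorem}

\begin{proof}
Suppose that there are pairs $(\fb_i,r_i)$ of neither type, over fields $L_i$ whose characteristics tend to infinity. Since $\eps_n\le1/2$, the blow-up of the origin shows that $r_i<2n$. So we may assume that $r_i=r$ is constant. Let $L$ be a non-principal ultraproduct of the $L_i$. It has characteristic $0$. Let $\fb\subset L[[x]]$ be generated by the coefficientwise limits of chosen generators of the $\fb_i$.

For a fixed $d$, regard $\fb+\fm^d$ as an ideal of $L[x]$. A log resolution of $\fm\cdot(\fb+\fm^d)$ by blow-ups with smooth centres over the origin spreads out over a finitely generated subring of $L$. That subring maps to $L_i$ for almost all $i$ in the sense of the ultrafilter. Hence, for almost all $i$, the ideal $\fm\cdot(\fb_i+\fm^d)$ has a log resolution of the same kind and with the same numerical data.

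First suppose that $\lct(\fb+\fm^d)<r$ for some $d$. A product of $r$ general elements of $\fb+\fm^d$ then has threshold $\lct(\fb+\fm^d)/r<1$. By the definition of $\eps_n$ we get $\lct(\fb+\fm^d)\le(1-\eps_n)r$. Specializing a divisor that computes this threshold, we see that almost all $(\fb_i,r)$ are of type II. This is a contradiction.

Thus $\lct(\fb+\fm^d)\ge r$ for all $d$, and so $\lct(\fb)\ge r$ by \cite[Proposition 2.5]{dFM}. Log resolutions exist over $L[[x]]$, and divisors centred at the closed point come from divisors over $\bA^n_L$ (see \cite[Sections 2 and 3]{dFEM}). Hence there are $t\ge0$ and a divisor $E$ centred at the origin such that $\fb^r\fm^t$ is log canonical and
$$A(E)=ra+tb,\qquad a=\ord_E\fb,\quad b=\ord_E\fm.$$
Fix $d$ with $db>a$. Then $(\fb+\fm^d)^r\fm^t$ is log canonical and $\ord_E(\fb+\fm^d)=a$. We specialize a log resolution on which $E$ appears. By Lemma \ref{lem:zhu} and \eqref{eq:trunc}, almost all $i$ satisfy
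$$c_{\fb_i}(a,b)\le ra+tb,\qquad c_{\fb_i}(a',b')\ge ra'+tb'\quad\text{whenever }db'\ge a'.$$
Fix such an $i$, and let $m\ge1$ be arbitrary. For $N\gg0$ we have $d(Nb+1)\ge Na+m$. Lemma \ref{lem:subadd} gives
$$r(Na+m)+t(Nb+1)\le c_{\fb_i}(Na+m,Nb+1)\le N(ra+tb)+c_{\fb_i}(m,1).$$
Therefore $c_{\fb_i}(m,1)\ge rm$. So $(\fb_i,r)$ is of type I, which is again a contradiction.
\end{proof}

From now on, we choose the $p_n$ so that $p_n\ge2/\eps_n$ and $p_1\le p_2\le\cdots$.

We now attach a pair $(\fb,r)$ to a closed point. We refer to the following as the \emph{local situation}. The field $K$ is separably closed of characteristic $p$, and $k=\oK$. The scheme $X$ is regular, irreducible and of finite type over $K$, of dimension $n\ge1$. The point $P\in X$ is closed, with local ring $\cO$, maximal ideal $\fm_P$ and residue field $L\subset k$. We put $V=X\otimes_Kk$, and $Q\in V$ is the unique point above $P$. We fix a presentation
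$$L=K[T_1,\dots,T_r]/(s_1^{q_1},\dots,s_r^{q_r})$$
as in Lemma \ref{lem:field}. If $r=0$, then $X$ is smooth at $P$, so we assume $r\ge1$.

Lift the classes of the $T_j$ to $\sigma_j\in\cO$, and write again $s_j$ for $s_j(\sigma)\in\cO_{V,Q}$. The elements $s_j^{q_j}$ lie in $\fm_P$. Put
$$\fg=(s_1^{q_1},\dots,s_r^{q_r})\subset\cO,$$
and let $Z$ be the subscheme that they define near $P$. It is the fibre of $\sigma:X\to\bA^r_K$ through $P$. In particular $Z$ is an $L$-scheme, and $P$ is an $L$-rational point of $Z$.

Every field of characteristic $p$ is formally smooth over $\mathbb{F}_p$. So the map $L\to\widehat{\cO}/\fg\widehat{\cO}$ lifts to a coefficient field of $\widehat{\cO}$, which need not contain $K$. We obtain
$$\widehat{\cO}=L[[x_1,\dots,x_n]],\qquad\fb=\fg\widehat{\cO},$$
and $\widehat{\cO}_{Z,P}=L[[x]]/\fb$ as $L$-algebras. We say that $P$ is of type I or II if $(\fb,r)$ is.

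\begin{lemma}\label{lem:typeI}
If $P$ is of type I, then $V$ is reduced, and a generator of $\omega_{V,Q}$ has no pole along any divisor with centre $Q$.
\end{lemma}

\begin{proof}
Consider the morphism $J_m(V)_Q\to J_m(\bA^r_k)_{\sigma(Q)}\simeq\bA^{r(m-1)}_k$. Its fibre over the constant jet is $J_m(Z\otimes_Lk)_Q$, which has dimension $nm-c_\fb(m,1)\le nm-rm$. Every component of $J_m(V)_Q$ meets this fibre. Hence
\begin{equation}\label{eq:few}
\dim J_m(V)_Q\le nm-r<nm\qquad\text{for all }m.
\end{equation}

Suppose that $V$ is not reduced. Being irreducible and Cohen--Macaulay, it is then generically non-reduced. So it contains a locally closed subscheme $U\times\Spec k[z]/(z^2)$ with $U$ smooth and dense. The $k$-points of $J_m$ of this subscheme form an irreducible family of dimension $nm+\lfloor m/2\rfloor$, whose closure contains the constant jet at $Q$. Thus $\dim J_m(V)_Q\ge nm+\lfloor m/2\rfloor-n$. This contradicts \eqref{eq:few} for $m\ge2n$.

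The second assertion now follows from \eqref{eq:few} and Lemma \ref{lem:ir}.
\end{proof}

\section{Bound I: Local genus}
In this section, we prove Theorem \ref{thm:A} and its explicit form for surfaces. The point is that a divisor as in type II, which lives over the regular scheme $X$, produces about $\eps_np$ forms with poles after base change.

\begin{lemma}\label{lem:trace}
In the local situation, suppose that $P$ is of type II, and put $N=\lfloor\eps_np\rfloor$. Let $K\subset F\subset k$ be a field with $s_1,\dots,s_r\in F[T]$. Let $R=\cO\otimes_KF$ and let $\theta$ generate $\omega_R$. Then there is a model $Y$ of $R$, finite over the punctured spectrum, such that
$$\theta,\ s_1\theta,\ \dots,\ s_1^{N-1}\theta$$
are $F$-linearly independent modulo $H^0(Y,\omega_Y)$. In particular, $g(R)\ge N$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:bc}(1) we may assume that $F/K$ is finite. Then $R$ is finite and free over $\cO$, and
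$$R/\fm_PR=L\otimes_KF=F[s_1,\dots,s_r]/(s_1^{q_1},\dots,s_r^{q_r}).$$
So $R$ has residue field $F$. We trivialize $\omega_\cO$ and identify $\omega_R$ with $\Hom_\cO(R,\cO)$.

The centres of the blow-ups $W\to\bA^n_L$ lie over the origin, and $\widehat{\cO}=L[[x]]$. Hence we can perform the same blow-ups on $\Spec\cO$. We obtain a regular scheme $X'\to\Spec\cO$ containing $E$, with the same log discrepancy $a=A(E)$ and with $\ord_E\fg=\ord_E\fb=:l$. (We allow $l=\infty$.) Let $Y$ be the normalization of $(X'\otimes_KF)_{\mathrm{red}}$.

Let $D$ be the local ring of $X'$ at the generic point of $E$, and let $e\in D$ be a uniformizer. Let $\widetilde{D}$ be the local ring of $Y$ above it, with valuation $w$ normalized by $w(e)=1$. At this point, duality for the finite morphism $Y\to X'$ gives
$$\omega_Y=\Hom_D(\widetilde{D},e^{1-a}D),$$
and the trace to $\omega_R$ is composition with $R\to\widetilde{D}$. Consequently, for $h,u\in R$,
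\begin{equation}\label{eq:trace}
h\theta\in H^0(Y,\omega_Y)\ \text{ and }\ w(u)\ge a\quad\Longrightarrow\quad\theta(hu)\in eD\cap\cO=\fm_P.
\end{equation}

Let $h\neq0$ be an $F$-linear combination of $1,s_1,\dots,s_1^{N-1}$, and let $s_1^j$ be its lowest term. Put
$$u=c\,s_1^{q_1-1-j}s_2^{q_2-1}\cdots s_r^{q_r-1},\qquad c\in F.$$
As $c$ varies, $hu$ runs through the socle of $R/\fm_PR$. The reduction of $\theta$ generates $\Hom_L(R/\fm_PR,L)$, so it does not vanish on this non-zero ideal. We may therefore choose $c$ with $\theta(hu)\notin\fm_P$.

On the other hand, $s_i^{q_i}\in\fg$ gives $w(s_i)\ge l/q_i$. Since $q_i\ge p$ and $r+j\le r(j+1)\le r\eps_np$, we get
$$w(u)\ge l\Bigl(r-\frac{r+j}{p}\Bigr)\ge(1-\eps_n)\,rl\ge a.$$
By \eqref{eq:trace}, $h\theta\notin H^0(Y,\omega_Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose first that $\oX$ is not canonical at a proper generization $Q'$ of $Q$. A model at $Q'$ extends to a model at $Q$, so $g(\oX,Q)=\infty$. Moreover $\oX$ is not log canonical at $Q'$. Indeed, it is non-reduced there if $Q'$ has codimension $0$, and otherwise we use induction on $n$. So we may assume that $\oX$ is canonical at every proper generization of $Q$. Then $\cO_{\oX,Q}$ is reduced, its punctured spectrum is normal, and a generator $\theta$ of its dualizing module has a pole along a divisor with centre $Q$.

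Let $K$ be the ground field and let $P\in X$ be the image of $Q$. Apply Lemma \ref{lem:field} to $\kappa(P)/K$ inside an algebraic closure $k$ of $\kappa(Q)$. This gives $t$, $K'$ and $F$. Lifting $t$ to $\cO_{X,P}$, we make this ring a $K(t)$-algebra. Let $\cO$ be the localization of $\cO_{X,P}\otimes_{K(t)}K'$ at the kernel of the map to $\kappa(P)K'\subset k$. It is the local ring of a regular $n$-dimensional $K'$-scheme of finite type at a closed point. The ring $R=\cO\otimes_{K'}F$ is a localization of $\cO_{\oX,Q}\otimes_{\oK(t)}\oK(t)^{\mathrm{sep}}$. By Lemma \ref{lem:bc}(2), it suffices to prove both assertions for $R$. As $R$ is not regular, we have $r\ge1$, and we are in the local situation over $K'$.

If the closed point of $\cO$ were of type I, then $\cO\otimes_{K'}k$ would be reduced by Lemma \ref{lem:typeI}. By Lemma \ref{lem:bc}(1), $\theta$ would have a pole along a divisor over its closed point, contrary to Lemma \ref{lem:typeI}. Hence the point is of type II by Theorem \ref{thm:gap}. Lemma \ref{lem:trace} gives $g(R)\ge\lfloor\eps_np\rfloor$.

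Since $\eps_np\ge2$, the same lemma shows that $s_1\theta$ has a pole on a model $Y$ that is finite, hence an isomorphism, over the punctured spectrum of $R$. This pole lies over the closed point, where $s_1$ vanishes. So $\theta$ has a pole of order at least two, and $R$ is not log canonical.
\end{proof}

For surfaces, Theorem \ref{thm:gap} can be replaced by inspection.

\begin{theorem}\label{thm:surface}
Let $X$ be a regular surface over a field of any characteristic $p>0$, and let $Q$ be an isolated singular point of $\oX$ with geometric genus $p_g$. Then either $Q$ is of type $A_{p^e-1}$ for some $e\ge1$, or $p\le6p_g+5$.
\end{theorem}

\begin{proof}
We may assume that $p\ge7$ and that we are in the local situation. If $P$ is of type II, then $p_g\ge\lfloor p/6\rfloor$ by Lemma \ref{lem:trace}, which is the assertion. We check that $P$ is of type II in the following three cases.
\begin{itemize}
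\item If $r\ge3$, take the blow-up of the origin, with $A(E)=2$.
\item If $r=2$ and $\fb\ne\fm$, we may assume $\fb\subset(x_1,x_2^2)$. The monomial divisor with weights $(2,1)$ has $A(E)=3$ and $\ord_E\fb\ge2$.
\item If $r=1$ and $\fb$ is generated by an element of $\fm^2$ with degenerate quadratic part, we may assume $\fb\subset(x_1^2)+\fm^3$. The monomial divisor with weights $(3,2)$ has $A(E)=5$ and $\ord_E\fb\ge6$.
\end{itemize}
If $r=2$ and $\fb=\fm$, or if $r=1$ and $\fb\not\subset\fm^2$, then the fibre of $V\to\bA^r_k$ is smooth of dimension $2-r$ at $Q$. So $V$ is smooth at $Q$, which is excluded.

In the remaining case $r=1$ and $s_1^{q_1}=\sum c_{ij}y_iy_j$, where $y_1,y_2$ generate $\fm_P$ and $(c_{ij})$ is an invertible symmetric matrix over $\cO$. The maximal ideal of $\cO_{V,Q}$ is generated by $s_1,y_1,y_2$. After a change of coordinates, $\widehat{\cO}_{V,Q}$ is a two-dimensional quotient of the domain $k[[s,x,z]]/(s^{q_1}-xz)$, hence equal to it.
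\end{proof}

\begin{remark}\label{rem:local}
Let $a_1=2$, $a_{i+1}=a_1\cdots a_i+1$ and $N_n=a_1\cdots a_n$, so that $\sum_{i\le n}1/a_i=1-1/N_n$. For $p\nmid N_n$, the geometric generic fibre of the function $y^p+\sum x_i^{a_i}$ on $\bA^{n+1}$ has the isolated singularity
$$s^p+x_1^{a_1}+\dots+x_n^{a_n}=0.$$
Its normalized weighted blow-up has only toric singularities, so it computes the local genus. The form $x^\beta s^j\theta$ is regular there if and only if $\sum(\beta_i+1)/a_i+(j+1)/p>1$. Hence the local genus is $\lfloor p/N_n\rfloor$. As $N_1=2$, $N_2=6$ and $N_3=42$, Theorem \ref{thm:A} is sharp for $n\le3$, and so is Theorem \ref{thm:surface}. The example also shows that Tate's divisibility statement does not extend to normal surfaces.
\end{remark}

\section{Bound II: Projective varieties}
In this section, we prove Theorem \ref{thm:B}. We show that a curve through a point of type II has many more deformations than its canonical degree predicts. Bend and break turns this into a lower bound for a Seshadri constant.

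In the local situation, let $P_k=\Spec(L\otimes_Kk)$. It is the subscheme of $V$ defined by $\fm_P\cO_V$.

\begin{lemma}\label{lem:jets}
If $P$ is of type II, there is a constant $c_P$ such that
$$\dim_\lambda J_m(V)\ge nm+r\Bigl(\eps_n-\frac1p\Bigr)m-c_P$$
for all $m\ge1$ and all closed points $\lambda\in J_m(P_k)$.
\end{lemma}

\begin{proof}
Since $P_k=\Spec k[s_1,\dots,s_r]/(s_1^{q_1},\dots,s_r^{q_r})$, the scheme $\Lambda=J_m(P_k)_{\mathrm{red}}$ is an affine space of dimension
$$\sum_j\bigl(m-\lceil m/q_j\rceil\bigr)\ge rm(1-1/p)-r.$$
The $L$-structure of $Z$ and its point $P$ give a morphism $J_m(Z\otimes_Kk)\to J_m(P_k)$ with a section. Put $a=A(E)$ and $l=\ord_E\fb$. We claim that every closed fibre has dimension at least
$$d_m=nm-(1-\eps_n)rm-a-n$$
at its point on the section. By upper semicontinuity of fibre dimension, the same then holds over the generic point of $\Lambda$. So $J_m(Z\otimes_Kk)\subset J_m(V)$ has an irreducible closed subset of dimension at least $d_m+\dim\Lambda$ containing all of $\Lambda$. This proves the lemma.

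To prove the claim, view $\lambda$ as a $K$-algebra homomorphism $L\to k[\tau]/(\tau^m)$. The fibre over $\lambda$ consists of the $\lambda$-linear jets of $Z$, and its point on the section is $x=0$. Lift $\lambda$ to a ring homomorphism $L\to k[[\tau]]$, and base change $W\to\bA^n_L$ along it. We obtain a morphism of smooth $k[[\tau]]$-schemes. Choose a general $k$-point of $E$, and \'etale coordinates $e,y_2,\dots,y_n$ centred there such that $e$ defines $E$. The Jacobian determinant of the morphism is then $e^{a-1}$ times a unit.

Let $\nu=\max(1,\lceil m/l\rceil)$. The sections through the chosen point with $\ord_\tau e\ge\nu$, taken modulo $\tau^m$, form an affine space $\mathcal{A}$ of dimension $nm-\nu-(n-1)$. The ideal $\fb$ vanishes on these sections modulo $\tau^m$. So $\mathcal{A}$ maps to the fibre over $\lambda$, and the sections with $e=0$ map to $x=0$.

At the class of a section with $\ord_\tau e=\nu$, the differential of this map is given by the Jacobian matrix. Its determinant has order $\nu(a-1)$, so its kernel modulo $\tau^m$ has dimension at most $\nu(a-1)$. Hence the irreducible image of $\mathcal{A}$ has dimension at least $nm-\nu a-(n-1)$. Finally $\nu a\le ma/l+a\le(1-\eps_n)rm+a$, and the claim follows.
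\end{proof}

\begin{lemma}\label{lem:hom}
Let $V$ be an integral projective local complete intersection of dimension $n$ over $k$, and let $H$ be an ample Cartier divisor. Let $C$ be a smooth projective curve of genus $g$, and let $\varphi:C\to V$ be a non-constant morphism whose image meets the smooth locus. For every effective divisor $B\subset C$ we have
$$\dim_{\varphi|_B}\Hom(B,V)-K_V\cdot C+n(1-g-\deg B)\le n(2H\cdot C+1).$$
\end{lemma}

\begin{proof}
We show that $\dim_\varphi\Hom(C,V)$ lies between the two sides. Let $\mathbb{L}$ be the derived pullback to $C$ of the cotangent complex of $V$. It is a two-term complex of vector bundles, of rank $n$ and degree $K_V\cdot C$. Its differential is injective at the generic point, so $\Ext^2(\mathbb{L},\cO_C(-B))=0$.

By \cite[III.2.2.4]{Ill}, the restriction morphism $\Hom(C,V)\to\Hom(B,V)$ has relative tangent space $\Ext^0(\mathbb{L},\cO_C(-B))$ and relative obstruction space $\Ext^1(\mathbb{L},\cO_C(-B))$ at $\varphi$. Let $h^0$ and $h^1$ be their dimensions. The complete local ring of the source is then obtained from that of the target by adjoining $h^0$ variables and imposing at most $h^1$ equations. By Riemann--Roch, $h^0-h^1=-K_V\cdot C+n(1-g-\deg B)$. This gives the lower bound for $\dim_\varphi\Hom(C,V)$.

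Let $N=2H\cdot C+1$, and suppose that $\dim_\varphi\Hom(C,V)>nN$. Choose $N$ points of $C$ that map to the smooth locus. Fixing their images imposes at most $nN$ conditions, so $\varphi$ moves in a positive-dimensional family fixing them. By bend and break \cite[Proposition 3.5]{Deb}, $V$ then contains a rational curve of $H$-degree at most $2H\cdot C/N<1$. This is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We may assume that $K$ is separably closed and that $X$ is irreducible. Then $V=\oX$ is integral, because it is irreducible, Cohen--Macaulay and generically smooth. Let $P\in S$. The point of $V$ above $P$ is an isolated singularity that is not canonical. By Lemma \ref{lem:typeI}, $P$ is not of type I. So it is of type II by Theorem \ref{thm:gap}. Put $\delta=\eps_n-1/p$, and note that $\delta\ge\eps_n/2>0$.

Let $\varphi:C\to V$ be a non-constant morphism from a smooth projective curve of genus $g$. Let $B\subset C$ be the divisor defined by the pullback of the ideal of the reduced subscheme $S\subset X$. The scheme $\Hom(B,V)$ is a product of jet schemes, and each factor of $\varphi|_B$ is a jet of some $P_k$ with $P\in S$. Put $c=\max_{P\in S}c_P$. Lemmas \ref{lem:jets} and \ref{lem:hom} give
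$$\delta\deg B\le(K_V+2nH)\cdot C+ng+c\cdot\#\operatorname{Supp}B.$$
Now compose $\varphi$ with a $k$-linear Frobenius morphism $C'\to C$ of degree $p^e$. This multiplies $\deg B$ and the intersection number by $p^e$, and it changes neither $g$ nor $\#\operatorname{Supp}B$. Letting $e\to\infty$, we obtain
\begin{equation}\label{eq:seshadri}
\delta\deg B\le(K_V+2nH)\cdot C.
\end{equation}

Let $\beta:\widetilde{X}\to X$ be the blow-up of $S$, with exceptional divisor $G$. By \eqref{eq:seshadri}, the class $\beta^*(K_X+2nH)-\delta G$ is non-negative on every curve that is not contracted by $\beta$. It is positive on the contracted curves. Hence it is nef. Since $X$ is regular, its top self-intersection is
$$(K_X+2nH)^n-\delta^n\sum_{P\in S}[\kappa(P):K]\ge0.$$
This is the first assertion. For the second, take $H=K_X$, and note that $[\kappa(P):K]\ge p$ for every $P\in S$.
\end{proof}

\begin{remark}\label{rem:global}
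The linear dependence on $K_X^n$ is optimal. Fix $d\gg n$ and forms $f,h$ of degree $d$ on $\mathbb{P}^n_{\mathbb{Q}}$ such that the only singularity of $f=0$ is an ordinary point of multiplicity $n+1$, and $h$ is general. For $p\gg0$ and $K=\mathbb{F}_p(u)$, consider
$$X=\{(y_1^p-uy_0^p)\,h(x)+y_0^p\,f(x)=0\}\subset\mathbb{P}^1_K\times\mathbb{P}^n_K.$$
It is the generic member of a pencil and is smooth along the base locus, so it is regular. Its non-smooth points lie over the finitely many singular points of members of the pencil spanned by $f$ and $h$. The hypersurface $\oX$ has a point of multiplicity $n+1$, so it is not canonical. The divisor $K_X$ is ample, and
$$K_X^n=p(d-n-1)^n+nd(p-2)(d-n-1)^{n-1}$$
grows linearly in $p$.
\end{remark}

\end{document}
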